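# Exact Euclidean Minimum-Weight Perfect Matching in Subquadratic Time in Every Fixed Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A minimum-weight perfect matching of $n$ points in the plane can be computed in $\tilde O(n^{3/2})$ time (Varadarajan, 1998). To our knowledge, no subquadratic exact algorithm was known in any dimension $d\ge3$. We give one for every fixed $d$. In $\mathbb R^3$ it takes $O(n^{16/9+\varepsilon})$ expected time. The coordinates are arbitrary reals, and the running time does not depend on their spread. We adapt the boundary-erasing method of Raghvendra, Shirzadian and Sowle from the offline $k$-server problem to the blossom algorithm. We use it both to divide the problem and to make each augmentation cheaper.

## 1. Introduction

Given an even number $n$ of points in $\mathbb R^d$, we want to pair them up so that the total length of the pairs is minimum. Any two points may be paired.

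### Previous results

Edmonds' algorithm [12] can be implemented in $O(n^3)$ time [14]. For integer weights of size at most $W$, scaling takes $O(n^{5/2}\log(nW))$ time [11]. Any graph algorithm that lists all edges needs $\Omega(n^2)$ time.

In the plane, Vaidya [20] obtained $O(n^{5/2}\log^4n)$ and Varadarajan [21] obtained $O(n^{3/2}\log^5n)$. The exponent $3/2$ is still the best known; see [8] for a recent account. In higher dimensions, fast algorithms are known for approximate solutions [6]. The fractional relaxation, which has no blossom constraints, can be solved in $O(n^{2-1/d})$ time [13].

We know of no subquadratic exact algorithm for any $d\ge3$. Extending Varadarajan's method directly does not give one. It would make about $n^{1-1/d}$ augmentations, each requiring weighted nearest-neighbor computations on $n$ points. With the best known range searching, the total is $n^{2+\varepsilon}$ for $d=3$ and more for larger $d$.

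### New results

As in [20, 21], we use a real RAM that evaluates distances in constant time. Our algorithms are randomized and always correct. All time bounds are expectations over the random choices, for worst-case input.

**Theorem 1.** Fix $d\ge3$ and $\varepsilon>0$. A Euclidean minimum-weight perfect matching of $n$ points in $\mathbb R^d$ can be computed exactly in time
$$O\Big(n^{\,2-\frac{2}{d(\lfloor d/2\rfloor+2)}+\varepsilon}\Big).$$

| Exponent, omitting $\varepsilon$ | $d=3$ | $d=4$ | $d=5$ | large $d$ |
|---|---|---|---|---|
| General graphs, real weights | 3 | 3 | 3 | 3 |
| Direct extension of [21] | 2 | 9/4 | 23/10 | $3-\Theta(1/d)$ |
| **Theorem 1** | **16/9** | **15/8** | **19/10** | $2-\Theta(1/d^2)$ |

Theorem 1 follows from a reduction that works for any norm. Write $|uv|=\|u-v\|$. For $0<\gamma\le1$, say that a norm has property **NN($\gamma$)** if the following problem can be solved in $\tilde O(N^{2-\gamma})$ time:

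> Given sets $X,Y$ with $|X|+|Y|=N$ and real weights $y_u$ for $u\in X$, find for every $q\in Y$ a point $u\in X$ minimizing $|uq|-y_u$.

**Theorem 2.** Fix $d\ge2$ and a norm on $\mathbb R^d$ with property NN($\gamma$). A minimum-weight perfect matching of $n$ points can be computed in $\tilde O(n^{2-\gamma/d})$ time.

This gives $O(n^{2-1/(d(d+1))+\varepsilon})$ for $\ell_p$ with any fixed integer $p\ge1$. It gives $\tilde O(n^{2-1/d})$ for $\ell_1$ and $\ell_\infty$, where the direct extension would do equally well.

### The idea and its sources

Raghvendra, Shirzadian and Sowle [19], building on [16], solve the offline $k$-server problem as a bipartite matching problem in a hierarchy of cells. They bound a point's dual variable by its distance to the boundary of its cell. A boundary can then be erased without losing dual feasibility. Erasing it frees few points, because few points lie near it and all but one request in each small grid cell can be served locally.

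We prove a counterpart for the blossom algorithm (Lemma 4): *the boundary constraint can be imposed on an entire cluster by giving up one matching edge.* The lemma needs dual feasibility only inside that cluster. We use it in two ways.

1. It merges two recursive solutions while leaving only $O(n^{1-1/d})$ vertices free.
2. It lets us ignore most edges while matching these vertices. With $k$ free vertices, we work in a union of overlapping cliques of size about $n/k$, and allow all other dual constraints to be violated. We then restore all those constraints at once, leaving at most $k/2$ vertices free.

The second use is what breaks the quadratic bound. It reduces the cost of $k$ augmentations from $\tilde O(k\,n^{2-\gamma})$ to $\tilde O(k^{\gamma}n^{2-\gamma})$.

Several other ingredients are adapted from earlier work. Geometric divide-and-conquer for the blossom algorithm, and candidate edges drawn from a semi-separated pair decomposition, are due to Varadarajan [21]. Lighter decompositions appear in [1, 2], and our ring construction follows [2, 17]. Dissolving the blossoms around a vertex is a standard operation in matching reoptimization [7, 10].

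**Conventions.** Constants depend on $d$, the norm and $\varepsilon$, and $\tilde O$ hides powers of $\log n$. We take integer parts only of numbers of size $n^{O(1)}$, which binary search can do. We assume that the points are distinct: by the triangle inequality, two coincident points can be matched to each other and removed.

## 2. States and the capping lemma

A **state** on a point set $V$ consists of:

- a matching $M$;
- a laminar family $\Omega$ of odd sets of size at least 3, called *blossoms*;
- numbers $y_v\in\mathbb R$ for $v\in V$, and $z_B\ge0$ for $B\in\Omega$.

The *slack* of a pair of distinct points is
$$s(u,v)=|uv|-y_u-y_v+\sum_{B\in\Omega:\;u,v\in B}z_B .$$
The *children* of a blossom are the maximal blossoms or singletons properly contained in it. A state must satisfy the usual conditions.

- **(S1)** The children of each blossom are joined into an odd cycle by specified edges, its *cycle edges*.
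- **(S2)** Each blossom $B$ contains $(|B|-1)/2$ edges of $M$, each a cycle edge of $B$ or of a blossom inside $B$. The remaining vertex of $B$ is its *base*.
- **(S3)** All matching edges and cycle edges are *tight*, that is, have slack zero.

The $O(|V|)$ edges in (S3) are the *support edges*. A vertex not covered by $M$ is *free*. A *supernode* is a maximal blossom, or a vertex in no blossom. We use the standard fact that a maximal blossom $B$ with a free base can be rematched along cycle edges, in $\tilde O(|B|)$ time, so that any chosen vertex becomes its base [12, 15].

A state may have negative slacks. It is **feasible on $X\subseteq V$** if $s(u,v)\ge0$ for all distinct $u,v\in X$.

**Lemma 3.** If a state is feasible on $V$ and $M$ is perfect, then $M$ has minimum weight.

*Proof.* A perfect matching has at most $(|B|-1)/2$ edges inside each blossom $B$. Summing $s\ge0$ over its edges shows that its weight is at least $\sum_vy_v-\sum_Bz_B(|B|-1)/2$. By (S2) and (S3), $M$ attains this bound. ∎

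Call a function $f$ a **cap** on $X$ if $f(u)+f(v)\ge|uv|$ for all distinct $u,v\in X$.

**Lemma 4 (capping).** Suppose a state on $V$ is feasible on $X$, and $f$ is a cap on $X$. In $\tilde O(|V|)$ time we can obtain a state with $y\le f$ on $X$. No $y_v$ increases, no slack decreases, and the number of free vertices grows by at most two.

*Proof.* Let $p\in X$ maximize $y_p-f(p)$. At most one edge of $M$ leaves the supernode of $p$; delete that edge if it exists. Rematch the supernode so that $p$ is free. Now $p$ is the base of every blossom containing it, so no edge of $M$ leaves such a blossom.

*Dissolve* every blossom $B$ containing $p$: subtract $z_B/2$ from $y_v$ for all $v\in B$, and remove $B$ from $\Omega$. Dissolving $B$ adds $z_B/2$ to the slack of each pair with exactly one end in $B$, and changes no other slack.

No remaining support edge has exactly one end in $B$. We have already seen this for matching edges. For cycle edges, note that a remaining blossom does not contain $p$, so by laminarity it lies inside $B$ or is disjoint from $B$. Thus we again have a state. No support edge now meets $p$, so we may replace $y_p$ by $\min(y_p,f(p))$.

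Let $q\in X\setminus\{p\}$, and let $Z$ be the original sum of $z_B$ over the blossoms containing both $p$ and $q$. We have lowered $y_q$ by exactly $Z/2$. In terms of the original values,
$$Z\;\ge\; y_p+y_q-|pq|\;\ge\;(y_p-f(p))+(y_q-f(q))\;\ge\;2\,(y_q-f(q)).$$
These inequalities use feasibility on $X$, the cap property and the choice of $p$, respectively. Hence the new value of $y_q$ is at most $f(q)$.

All the subtractions can be made in one traversal of the blossom forest. ∎

## 3. Spherical boundaries

Use a fixed grid to partition the unit sphere of the norm into $O(1)$ sets of diameter at most 1. A *cone with apex $o$* consists of all $x\ne o$ whose direction $(x-o)/|ox|$ lies in one given set. If $u,v$ lie in the same cone and $|ou|\ge|ov|$, the triangle inequality gives $|uv|\le(|ou|-|ov|)+|ov|\cdot1$. Thus, within a cone,
$$|uv|\le\max(|ou|,|ov|).\tag{1}$$

**Lemma 5 (ring).** There is a constant $0<\beta<1/2$ with the following property. Given a set $S$ with $|S|>1/\beta$ and an integer $1\le g\le n$, in $\tilde O(|S|+g)$ time we can find a point $c$ and radii $0<r\le\rho\le2r$ as follows. Put $w=r/g$ and
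$$S^-=\{x\in S:|cx|\le\rho-w/2\},\qquad S^+=\{x\in S:|cx|>\rho+w/2\}.$$
Let $S^0$ be the rest of $S$. Let $f(x)=\big||cx|-\rho\big|$ be the distance to the boundary sphere. Then:

1. $|S^-|\ge\beta|S|$, $\;|S^+|\ge|S|/2$, and $|S^0|\le|S|/g$.
2. $w<f(a)+f(b)\le|ab|$ for all $a\in S^-$ and $b\in S^+$.
3. Each of $S^-$ and $S^+$ can be partitioned, in the same time, into $O(g^{d-1})$ groups on which $f$ is a cap.

*Proof.* Choose a constant $\lambda\ge2$ such that a ball of radius 4 can be covered by $\lambda$ sets of diameter less than 1. Put $\beta=1/(2\lambda)$ and $h=\lceil\beta|S|\rceil\ge2$. For $p\in S$, let $r(p)>0$ be the radius of the smallest closed ball centered at $p$ that contains at least $h$ points of $S$. Let $r^*=r(p^*)$ be the smallest of these radii.

At least $h$ points $p$ lie within distance $r^*$ of $p^*$, and each has $r(p)\le2r^*$. For such a point, the ball of radius $2r(p)$ around $p$ is covered by $\lambda$ sets of diameter less than $r^*$. By the minimality of $r^*$, each of these sets contains at most $h-1<\beta|S|$ points. So the ball contains at most $|S|/2$ points.

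Sample $c\in S$ until the ball of radius $2r(c)$ around it contains at most $|S|/2$ points. This takes $O(1)$ expected trials, each of linear cost. Set $r=r(c)$. Split the radii in $(r,2r]$ into $g$ half-open intervals of length $w$. Let $\rho$ be the midpoint of the interval whose shell contains the fewest points. This gives (1) of the lemma. Statement 2 follows from $f(a)+f(b)=|cb|-|ca|$.

For statement 3, treat $S^-$ and $S^+$ separately. Points with $|cx|\le4r$ have $w/2\le f(x)\le3r$. For each $\sigma=2^iw/2\le3r$ with $i\ge0$, group the points with $\sigma\le f(x)<2\sigma$ by a grid of cubes of diameter $\sigma$. Then $f$ is a cap on each group.

The cubes used at scale $\sigma$ lie in the region $\{f\le3\sigma\}$, which has volume $O(r^{d-1}\sigma)$. Hence there are $O((r/\sigma)^{d-1})$ of them. Since $d\ge2$, the sum over all scales is $O(g^{d-1})$.

Group the points with $|cx|>4r$ into $O(1)$ cones with apex $c$. By inequality (1), two points of such a group satisfy
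$$|uv|\le|cu|+|cv|-4r\le f(u)+f(v).\qquad∎$$

**Corollary 6 (erasing a boundary).** Suppose a state is feasible on $S^-$ and on $S^+$. Then $O(g^{d-1})$ cappings make every slack between $S^-$ and $S^+$ nonnegative, without decreasing any slack.

*Proof.* Apply Lemma 4 to each group. Cappings preserve feasibility and never raise $y$, so afterwards $y\le f$ on $S^-\cup S^+$. For $a\in S^-$ and $b\in S^+$ we then have $s(a,b)\ge|ab|-f(a)-f(b)\ge0$. ∎

Let $V$ have $m$ points, and let $t\ge1/\beta$. The **ring tree** $T(V,t)$ has root $V$. A node with at most $t$ points is a leaf. Any other node $S$ is split by Lemma 5 with $g=\lceil\log_2m\rceil$. Its children are the *overlapping* sets $S^-\cup S^0$ and $S^0\cup S^+$.

**Lemma 7.** Suppose $1/\beta\le t<m$.

1. $T(V,t)$ can be built in $\tilde O(m)$ time. It has $O(m/t)$ nodes, of total size $O(m\log m)$. Its leaves cover $V$ and have total size $O(m)$.
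2. Any two points of $V$ lie in a common leaf, or one lies in $S^-$ and the other in $S^+$ for some internal node $S$.
3. A state that is feasible on every leaf can be made feasible on $V$ by $O((m/t)\log^{d-1}m)$ cappings.

*Proof.* Each child of $S$ has between $\beta|S|$ and $(1-\beta)|S|$ points, so the depth is $O(g)$. The two children have total size at most $(1+1/g)|S|$. Thus each level, and also the set of all leaves, has total size at most $(1+1/g)^{O(g)}m=O(m)$. Each leaf has more than $\beta t$ points. This proves statement 1.

Two points of $S$ lie in a common child unless one is in $S^-$ and the other in $S^+$. This proves statement 2.

For statement 3, process the internal nodes from the bottom up. If the state is feasible on both children of $S$, Corollary 6 makes it feasible on $S$. Feasibility on other sets is preserved because no slack decreases. ∎

## 4. One augmentation on a union of small cliques

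This section proves the following.

**Proposition 8.** Assume NN($\gamma$). Let sets $C_1,C_2,\dots$, each of size at most $t$, cover a set $V$ of $m$ points, with $\sum_i|C_i|=O(m)$. Suppose a state on $V$ is feasible on every $C_i$, and some $C_i$ contains two free vertices. In $\tilde O(m\,t^{1-\gamma})$ time we can obtain a state that has two fewer free vertices and is feasible on every $C_i$.

### 4.1 Separated pairs

A **separated pair** consists of two disjoint nonempty sets $X,Y$, called its *sides*, a function $\varphi$ on $X\cup Y$, and a number $\delta\ge0$, such that:

- **(P1)** $\varphi(u)+\varphi(q)\le|uq|\le\varphi(u)+\varphi(q)+2\delta$ for $u,q$ on opposite sides;
- **(P2)** $|uv|<\varphi(u)+\varphi(v)-2\delta$ for distinct $u,v$ on the same side.

The definition is symmetric in the two sides.

**Lemma 9.** For any point set $C$, in $\tilde O(|C|)$ time we can construct separated pairs of subsets of $C$, of total size $\tilde O(|C|)$, such that any two points of $C$ lie on opposite sides of some pair.

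*Proof.* Suppose $X$ lies within distance $\delta$ of a point $o$. Suppose $Y$ lies in one cone with apex $o$, at distance more than $10\delta$ from $o$. Set $\varphi=3\delta$ on $X$ and $\varphi(q)=|oq|-4\delta$ on $Y$.

Then (P1) is the triangle inequality. Distinct $u,v\in X$ force $\delta>0$ and satisfy $|uv|\le2\delta<4\delta$. Distinct $u,v\in Y$ satisfy $|uv|<|ou|+|ov|-10\delta$ by inequality (1). So (P2) holds on both sides.

Now build $T(C,1/\beta)$. For any two points in a common leaf, use two singleton sides with $\delta=0$.

At an internal node $S$, cut $S^-$ by a grid of cubes of diameter $\delta=w/10$. There are $O(g^d)$ nonempty pieces. For each piece $X$, choose $o\in X$, split $S^+$ into $O(1)$ cones with apex $o$, and pair $X$ with each nonempty part. By Lemma 5, every point of $S^+$ is at distance more than $w=10\delta$ from $o$.

The pairs created at $S$ have total size $O(g^d|S|)$. Lemma 7 gives the size bound and the covering property. ∎

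Fix a separated pair and write $e(v)=y_v-\varphi(v)$. A side $X$ is **high** if $e(u)\ge0$ for some $u\in X$. For $q$ on the opposite side, a **best neighbor** of $q$ is a point $u\in X$ minimizing $|uq|-y_u$.

**Lemma 10.** Suppose the state is feasible on a high side $X$. Then one supernode contains all $u\in X$ with $e(u)\ge0$, and all best neighbors of all points on the opposite side.

*Proof.* Let $p$ maximize $e$ on $X$, so $e(p)\ge0$. If $u\in X\setminus\{p\}$ has $e(u)\ge-2\delta$, then (P2) gives
$$y_u+y_p\ge\varphi(u)+\varphi(p)-2\delta>|up|.$$
By feasibility, $u$ and $p$ share a blossom.

If $u$ is a best neighbor of $q$, then (P1) gives
$$\varphi(q)-e(u)\le|uq|-y_u\le|pq|-y_p\le\varphi(q)+2\delta-e(p).$$
Hence $e(u)\ge-2\delta$, and $u$ lies in the supernode of $p$. ∎

### 4.2 The search

We recall Edmonds' search [12, 15]. It runs on a graph $H$ that contains the support edges and whose edges have nonnegative slack. Each supernode is *outer*, *inner* or *unlabeled*, and its vertices inherit that label. Initially, the supernodes containing free vertices are the outer roots of alternating trees, and all others are unlabeled.

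- **Grow.** If a tight edge of $H$ joins an outer supernode to an unlabeled one, attach the latter as inner and its mate as outer.
- **Shrink.** If a tight edge of $H$ joins two outer supernodes of one tree, turn the resulting odd cycle into an outer blossom with $z=0$.
- **Expand.** Replace a maximal inner blossom with $z=0$ by its children. Those on the even alternating path through it stay in the tree, and the others become unlabeled.
- **Augment.** If a tight edge of $H$ joins outer supernodes of different trees, augment and stop.
- **Dual step.** If no other step applies, advance a clock $\tau$, initially 0. The value $y_v$ changes at rate $+1$ for outer vertices and $-1$ for inner vertices. The value $z_B$ changes at rate $+2$ for maximal outer blossoms and $-2$ for maximal inner blossoms.

We use the following standard properties. The steps preserve (S1)–(S3) and nonnegative slack on $H$. Only dual steps change $y$ or any slack, and they do not change slacks inside a supernode. An outer vertex stays outer. There are $O(m)$ grow, shrink and expand steps.

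Apply Lemma 9 to every $C_i$. To **refresh** a side $X$, compute a best neighbor $u\in X$ for every $q$ on the opposite side, and insert the edges $uq$ into $H$.

Start with $H$ equal to the set of support edges. Run the search, refreshing each side at most twice:

1. at the start;
2. at the first moment when it contains an outer vertex $u$ with $e(u)\ge0$.

A dual step is interrupted whenever a refresh is due.

### 4.3 Correctness

We claim that the state remains feasible on every $C_i$. As long as this holds, all inserted edges have nonnegative slack, so the search is well defined.

Suppose the claim fails. Slacks change linearly during a dual step. So there is a time $\tau_0$ such that the claim holds up to $\tau_0$, a dual step continues beyond $\tau_0$, and two points $u,q$ of some $C_i$ have zero and strictly decreasing slack at $\tau_0$.

These points lie in different supernodes, one outer and the other outer or unlabeled. In particular, $y_u+y_q=|uq|$. Take a separated pair with $u$ and $q$ on opposite sides. By (P1), $e(u)+e(q)\ge0$. By symmetry, assume $e(u)\ge0$. Let $X$ be the side containing $u$, and let $\tau_1\le\tau_0$ be the time of its latest refresh.

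*First, $X$ is high throughout $[\tau_1,\tau_0]$.* If the second refresh has occurred, the vertex that triggered it has stayed outer, so its value of $e$ has stayed nonnegative. Otherwise $u$ is not outer, and hence has never been outer. Then $y_u$ has never increased, so $e(u)\ge0$ throughout.

*Second, the best neighbor $u'$ chosen for $q$ at time $\tau_1$ is still a best neighbor at time $\tau_0$.* The set of times at which $u'$ is best is closed. Suppose it contains $\tau\in[\tau_1,\tau_0)$. Apply Lemma 10 to the state from which the clock advances beyond $\tau$. All best neighbors of $q$ at that time lie in one supernode, so their $y$-values change at the same rate. All other points of $X$ are strictly worse at time $\tau$. Thus $u'$ remains best for a positive time after $\tau$. It follows that $u'$ is best on the whole interval.

By Lemma 10, $u'$ and $u$ lie in the same supernode at time $\tau_0$. That supernode does not contain $q$, so
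$$0\le s(u',q)=|u'q|-y_{u'}-y_q\le|uq|-y_u-y_q=0 .$$
Thus $u'q$ is a tight edge of $H$ between the supernodes of $u$ and $q$. A grow, shrink or augment step applies, so the dual step cannot continue beyond $\tau_0$. This contradiction proves the claim.

Two free vertices in the same $C_i$ lie in different outer supernodes, so their slack decreases at rate 2. By the claim, the clock is bounded. There are only finitely many refreshes and non-dual steps, so the search ends with an augmentation.

### 4.4 Running time

Each separated pair has at most $t$ points, and their total size is $\tilde O(m)$. All refreshes together therefore take time
$$\sum_{(X,Y)}\tilde O\big((|X|+|Y|)^{2-\gamma}\big)=\tilde O(m\,t^{1-\gamma}).$$
They insert $\tilde O(m)$ edges.

Galil, Micali and Gabow [15] implement a search in $O((m+|H|)\log m)$ time, where $|H|$ is the number of edges. We describe the bookkeeping to show that edge insertions cause no difficulty.

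For an outer vertex $u$, store the constant $y_u-\tau$. Keep the outer supernodes in a union–find structure. Every other supernode is a vertex or a blossom that existed at the start, so it is an interval in a suitable fixed ordering of $V$. For each non-outer vertex $v$, store
$$\kappa_v=\min\{|uv|-(y_u-\tau): uv\in H,\ u\text{ outer}\}.$$

A balanced tree on this ordering supports three operations in $O(\log m)$ time: updating $\kappa_v$, adding a constant to $y$ on an interval, and minimizing $\kappa_v-y_v$ on an interval. The decrease of $y$ in an inner supernode is recorded by a time stamp. It is applied by one interval addition when that supernode is expanded or absorbed. Any current $y_v$ can thus be read in logarithmic time.

A heap holds the following event times:

- for an edge between two outer supernodes, the time it becomes tight (the entry is discarded if they have merged by then);
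- for an unlabeled supernode, the minimum of $\kappa_v-y_v$ over its vertices;
- for a maximal inner blossom, the time its $z$-value reaches zero;
- for an outer vertex $u$ and each side containing it, the first time at which $u$ is outer and $e(u)\ge0$.

An edge is examined when it is inserted and when one of its endpoints becomes outer. Each examination causes $O(1)$ tree and heap operations. Shrinking or expanding a blossom takes $O(\log m)$ additional time per child, and there are $O(m)$ such children in total. The final augmentation takes $\tilde O(m)$ time.

All work other than refreshing therefore takes $\tilde O(m)$ time. This proves Proposition 8. ∎

## 5. Repair and divide-and-conquer

**Theorem 11 (repair).** Assume NN($\gamma$). Suppose a state on a set $V$ of $m$ points is feasible on $V$ and has $k\ge1$ free vertices. In $\tilde O(k^\gamma m^{2-\gamma})$ time we can obtain a state that is feasible on $V$ and has at most one free vertex.

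*Proof.* By Lemma 7, we can fix $\Lambda=O(\log^{d-1}m)$ with $\Lambda\ge1/\beta$ such that the following holds whenever $1/\beta\le t<m$. The number of leaves of $T(V,t)$, plus twice the number of cappings in statement 3 of that lemma, is at most $\Lambda m/t$.

While the current number $k$ of free vertices exceeds $4\Lambda$, perform this round.

1. Set $t=2\Lambda m/k$, so that $1/\beta\le t<m$. Build $T(V,t)$.
2. While some leaf contains two free vertices, apply Proposition 8 with the leaves as the sets $C_i$.
3. Restore feasibility on $V$ by Lemma 7.

After step 2, each leaf contains at most one free vertex. Each capping in step 3 adds at most two. The round therefore ends with a state that is feasible on $V$ and has at most $\Lambda m/t=k/2$ free vertices.

Step 2 makes at most $k/2$ augmentations. They take total time
$$\tilde O(k\,m\,t^{1-\gamma})=\tilde O(k^\gamma m^{2-\gamma}).$$
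Steps 1 and 3 take $\tilde O(km)$ time, which is within the same bound. There are $O(\log m)$ rounds.

Once $k\le4\Lambda$, finish by applying Proposition 8 with the single set $C_1=V$. At most $2\Lambda$ augmentations remain, and they take $\tilde O(m^{2-\gamma})$ time in total. ∎

**Proof of Theorem 2.** For a set $S$ of $m$ points, of either parity, we compute a state that is feasible on $S$ and has at most one free vertex.

If $m\le1/\beta$, start with $M=\Omega=\emptyset$ and $y=0$, and apply Theorem 11. Otherwise proceed as follows.

1. Apply Lemma 5 with $g=\lceil m^{1/d}\rceil$.
2. Solve $S^-$ and $S^+$ recursively, and take the union of the two states.
3. Make this state feasible on $S^-\cup S^+$ by Corollary 6.
4. Add the points of $S^0$ as free vertices. Give each the value $-\max(0,\max_vy_v)$, where $v$ ranges over $S^-\cup S^+$. The state is now feasible on $S$.
5. Apply Theorem 11.

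Before step 5, the number of free vertices is at most
$$2+O(g^{d-1})+m/g=O(m^{1-1/d}).$$
Step 3 takes $\tilde O(m^{2-1/d})$ time. Step 5 takes time
$$\tilde O\big(m^{\gamma(1-1/d)+2-\gamma}\big)=\tilde O(m^{2-\gamma/d}),$$
which dominates because $\gamma\le1$.

The two subproblems are disjoint, and each has at most $(1-\beta)m$ points. The recursion has depth $O(\log n)$, and the total time is $\tilde O(n^{2-\gamma/d})$.

Since $n$ is even, the final matching is perfect. It has minimum weight by Lemma 3. ∎

## 6. Weighted nearest neighbors

It remains to verify NN($\gamma$), which is a standard application of range searching. A *threshold query* $(q,\theta)$ asks whether some $u\in X$ has $|uq|-y_u<\theta$.

**Lemma 12.** Suppose threshold queries on $N$ weighted points can be answered in $\tilde O(N^{1-\gamma})$ time after $\tilde O(N^{2-\gamma})$ preprocessing. Then NN($\gamma$) holds.

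*Proof.* Order $X$ randomly. Build a balanced binary tree on this order, with a threshold structure at every node.

For $q\in Y$, start with the first point of $X$. Repeatedly move to the first point with a strictly smaller value of $|uq|-y_u$, until there is none. Each move takes $O(\log N)$ threshold queries, by descending the tree. The visited points are the strict prefix minima of a random order, so their expected number is $O(\log N)$. ∎

We use the following result on halfspace emptiness [18, 4].

> Fix $D\ge4$ and $\varepsilon>0$, and let $h=\lfloor D/2\rfloor$. For $N\le\mu\le N^h$, a set of $N$ points in $\mathbb R^D$ can be preprocessed in $O(\mu^{1+\varepsilon})$ time so that one can decide whether a query halfspace is empty in $O(N^{1+\varepsilon}/\mu^{1/h})$ time.

Take $\mu=N^{2h/(h+1)}$ and rescale $\varepsilon$. The preprocessing time becomes $O(N^{2-2/(h+1)+\varepsilon})$, and the query time becomes $O(N^{1-2/(h+1)+\varepsilon})$.

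**Proof of Theorem 1.** In the Euclidean norm, $|uq|-y_u<\theta$ holds exactly when $y_u>-\theta$ and
$$\big(\|u\|^2-y_u^2\big)-2\langle q,u\rangle-2\theta y_u+\|q\|^2-\theta^2<0 .$$
The first condition selects a suffix of $X$ in order of weight. This suffix is a union of $O(\log N)$ canonical subsets of a balanced tree. The second is a halfspace condition on the lifted point $(u,\,y_u,\,\|u\|^2-y_u^2)\in\mathbb R^{d+2}$.

Build a halfspace structure for each canonical subset. With $D=d+2$, Lemma 12 gives NN($\gamma$) for every
$$0<\gamma<\frac{2}{\lfloor d/2\rfloor+2}.$$
Theorem 2 now gives the stated bound. ∎

**Other norms.** For $\ell_p$ with a fixed integer $p$, a threshold query is a semialgebraic range of constant complexity on the points $(u,y_u)\in\mathbb R^{d+1}$. Such queries take $O(N^{1-1/(d+1)+\varepsilon})$ time after $O(N\log N)$ expected preprocessing [5]. Thus NN($\gamma$) holds for every $0<\gamma<1/(d+1)$.

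For a fixed polyhedral norm $\|x\|=\max_j\langle v_j,x\rangle$, a threshold query asks for a point $u$ with $\langle v_j,u\rangle-y_u<\langle v_j,q\rangle+\theta$ for all $j$. This is an orthogonal range query in constant dimension, so range trees give NN(1). These facts give the bounds stated after Theorem 2.

## 7. Dependence on the dimension

The exponent in Theorem 1 tends to 2 as $d$ grows. The same is true of the best known bound for bichromatic closest pair in $\mathbb R^D$, which is $O(N^{2-2/(\lceil D/2\rceil+1)})$ for $D\ge3$ [3, 9]. The next reduction shows that a matching exponent bounded away from 2 for all $d$ would give the same for closest pairs of integer points.

**Proposition 13.** Euclidean bichromatic closest pair on $N$ points of $\mathbb Z^{d-1}$ reduces, with $O(N)$ arithmetic operations, to Euclidean minimum-weight perfect matching on $2N+2$ rational points in $\mathbb R^d$.

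*Proof.* Let $A,B$ be the two color classes, and let the integer $U\ge1$ bound the norms of all their points. Put
$$\eta=\tfrac1{20},\qquad L=100U^2,\qquad \omega(x)=\eta+\frac{\|x\|^2}{4(L-\eta)} .$$
Then $\omega<1/10$ on $A\cup B$. Create the points $p=(-2L,0)$ and $p'=(2L,0)$. For $a\in A$ and $b\in B$, create *twins*
$$a_1=(-L-\omega(a),a),\quad a_2=(-L,a),\qquad b_1=(L,b),\quad b_2=(L+\omega(b),b).$$
Direct calculation gives $|pa_1|-\omega(a)=|b_2p'|-\omega(b)=L-2\eta$.

The symmetric difference of a perfect matching with the set of twin edges consists of a $p$–$p'$ path and alternating cycles. Non-twin edges have length at least 1, so an optimal matching produces no cycles. It therefore minimizes the *net cost* of the path, which is the length of its non-twin edges minus the length of its twin edges.

The path $p\,a_1a_2\,b_1b_2\,p'$ has net cost
$$2L-4\eta+\sqrt{4L^2+\|a-b\|^2}\;\le\;4L-0.19 .\tag{2}$$

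First consider paths whose non-twin edges all advance in the order $p,A,B,p'$. Reversing a twin edge on such a path increases its cost. Such a path with at most one twin edge costs at least $4L-2\eta=4L-0.1$.

Any other path has $j\ge1$ non-twin edges that do not advance in this order. It has at most $2(j+1)\le4j$ twin edges. The length of each of the $j$ edges exceeds its gain in the first coordinate by at least $0.9$. The whole path thus has length at least $4L+0.9j$. Subtracting twice the length of its twin edges leaves a net cost of at least $4L+0.9j-0.8j>4L$.

So the optimal path has the form in (2), and it minimizes $\|a-b\|$. ∎

We do not claim that our exponents are optimal. The saving over quadratic time in the exponent is $\Theta(1/d^2)$, compared with $\Theta(1/d)$ for closest pairs. Whether Euclidean matching can be solved in $O(n^{2-1/d+\varepsilon})$ time remains open.
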